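\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Or}{\mathrm{O}}
\newcommand{\eps}{\varepsilon}

\title{Enumeration of Cusp Forms of Level One\\ and Weight Zero on $\GL_n$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Cusp forms of \emph{level one} and \emph{weight zero} are the automorphic representations that make up the cuspidal cohomology of $\GL_n(\Z)$. We count the self-dual ones when $n$ is a multiple of $8$. Their number is asymptotic to $2\prod_{k\le n/2}|B_{2k}|/(4k)$, which is $n^{n^2/4+o(n^2)}$. It follows that $\GL_n(\Z)$ has nonzero cuspidal cohomology with trivial coefficients for infinitely many $n$. The count combines Burnside's lemma, applied to a genus of Euclidean lattices, with Arthur's multiplicity formula.
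\end{abstract}

\section{Introduction}

A \emph{cusp form} on $\GL_n$ will mean a unitary cuspidal automorphic representation $\pi$ of $\GL_n$ over $\Q$. It has \emph{level one} if it is unramified at every prime. Its \emph{weights} are the $n$ eigenvalues of the infinitesimal character of $\pi_\infty$. It has \emph{weight zero} if these are $\frac{n-1}2,\frac{n-3}2,\dots,\frac{1-n}2$, as for the trivial representation. The cuspidal cohomology $H^*_{\rm cusp}(\GL_n(\Z),\mathbb C)$ is a direct sum of contributions of cusp forms of level one and weight zero. For even $n$, each self-dual one contributes a line in degree $n^2/4$; see \cite{Bor}, \cite[Lemme 3.14]{Clo} and \cite{BCG}.

Such forms have proved hard to find. Fermigier \cite{Fer} and Miller \cite{Mil} showed that there are none for $1<n<27$. Whether there is one for any $n>1$ was a well-known problem, raised for instance by Khare \cite{Kha} and by Chenevier and Renard \cite{CR}. Boxer, Calegari and Gee \cite{BCG} gave the first examples, for $n=79$, $105$ and $106$. They start from symmetric powers of a modular form and change the weight modulo a special prime, and this is not known to work for infinitely many $n$. In another direction, Chenevier and Renard \cite{CR}, Chenevier and Lannes \cite{CL}, Ta\"{\i}bi \cite{Ta17}, and Chenevier and Ta\"{\i}bi \cite{CT} count self-dual forms of level one in small rank. They compute the dimension of a space of automorphic forms on a classical group and subtract the endoscopic part. Their work made it plausible that forms of weight zero abound in large rank. To our knowledge, existence for infinitely many $n$ has remained open.

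We settle this question with an asymptotic formula. Let $c_n$ be the number of self-dual cusp forms of level one and weight zero on $\GL_n$, and put
\begin{equation}\label{eq:mu}
\mu_r=2\prod_{k=1}^r\frac{|B_{2k}|}{4k}=2\prod_{k=1}^r\frac{(2k-1)!\,\zeta(2k)}{(2\pi)^{2k}},
\qquad \log\mu_r=r^2\log r+O(r^2).
\end{equation}
Our main result is that, for an absolute constant $C$ and all large $n=2r$ divisible by $8$,
\begin{equation}\label{eq:main}
\boxed{\ |c_n-\mu_r|\le (C/r)^r\,\mu_r.\ }
\end{equation}
In particular, \emph{$H^{n^2/4}_{\rm cusp}(\GL_n(\Z),\mathbb C)$ is nonzero for every sufficiently large multiple $n$ of $8$, and its dimension is at least $n^{n^2/4-o(n^2)}$.}

Our use of Burnside's lemma is in the spirit of the enumeration of convex polyominoes by Gouyou-Beauchamps and Leroux \cite{GL}, who build on \cite{LRR}. They count orbits by Burnside's lemma, describe each symmetry class through smaller pieces, and reach the asymmetric objects by subtraction. Two steps of our proof resemble this. In Section \ref{sec:lattices} the objects are lattices, and a symmetric lattice is cut along the fixed space of a symmetry. That cutting is the one used by Bannai \cite{Ban} to compare masses of unimodular lattices; we need numbers of classes rather than masses. In Sections \ref{sec:forms} and \ref{sec:param} the objects are the parameters of automorphic forms on these lattices. We subtract, as in \cite{CR}, those assembled from smaller cusp forms. The new point is to bound them uniformly in the rank.

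Throughout, $r$ is large and $C$ denotes an absolute constant, which may change from one occurrence to the next. We use Arthur's classification \cite{Art} and its extension by Ta\"{\i}bi \cite{Ta19} as published theorems. Like other applications of \cite{Art}, ours inherits its reliance on the twisted weighted fundamental lemma; see \cite{AGIKMS} for the other results deferred in that book. Section \ref{sec:lattices} is independent of this theory.

\section{Preliminaries}

\subsection{Particular classes of cusp forms}

\subsubsection{Regular forms}\label{sec:regular}
Call a cusp form $\pi$ on $\GL_m$ \emph{regular} if it is self-dual and its weights are distinct and lie all in $\frac12+\Z$ or all in $\Z$. It is symplectic in the first case and orthogonal in the second. Let $I_w$ be the representation of the Weil group of $\R$ induced from $z\mapsto(z/|z|)^{2w}$. The Langlands parameter of $\pi_\infty$ is the sum of the $I_w$ over the positive weights $w$, plus a character of order at most $2$ if $m$ is odd. For these facts see \cite[Chapter 3]{CR}. The unramified components of $\pi$ are tempered \cite{Clo13}.

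The \emph{support} of a regular symplectic form is the set $A$ of positive integers such that its weights are $\pm(j-\frac12)$, $j\in A$. Let $\nu(A)$ be the number of such forms of level one with support $A$. Thus $c_{2r}=\nu(\{1,\dots,r\})$.

A regular form of level one has trivial central character, since that character is quadratic and everywhere unramified. For an integer $w$, the determinant of $I_w$ is the sign character. Hence an orthogonal one with $m$ even has an even number of positive weights.

In level one, root numbers come from the real place alone. There $\eps(I_w)=i^{2w+1}$ and $I_w\otimes I_u=I_{w+u}\oplus I_{|w-u|}$. So, for regular forms of level one, with $\pi$ symplectic of support $A$ and $\pi'$ orthogonal on $\GL_m$,
\begin{equation}\label{eq:eps}
\eps(\pi)=\prod_{j\in A}(-1)^j,\qquad
\eps(\pi\times\pi')=\eps(\pi)^m\prod_u(-1)^{\#\{j\in A\,:\,j\le u\}},
\end{equation}
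where $u$ runs over the positive weights of $\pi'$.

\subsubsection{Forms on $\GL_2$}\label{sec:gl2}
For each $z\ge1$ we need a symplectic form $\sigma_z$ with support $\{z\}$. Level one does not suffice for small $z$, so we allow ramification at $13$.

There is a classical cusp form of weight $2$ and level $13$ whose character $\eta$ has order $6$. Multiplying it by powers of the Eisenstein series of weight $2$ on $\Gamma_0(13)$ shows that $S_{2z}(13,\eta)\ne0$. As $\eta$ is primitive, this space contains a newform, which is a principal series at $13$. Twist it by a Dirichlet character modulo $13$ whose square is $\eta^{-1}$. The result $\sigma_z$ has trivial central character, so it is symplectic. It is unramified outside $13$. Its parameter at $13$ is $\xi\oplus\xi^{-1}$, with $\xi$ a tamely ramified unitary character.

\subsubsection{Forms on $\GL_4$}\label{sec:gl4}
For even $j\ge0$ and $k\ge5$, Tsushima's formula \cite{Tsu,Wak} for vector-valued Siegel cusp forms gives
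$$\dim S_{j,k}(\mathrm{Sp}_4(\Z))=\frac{(j+1)(k-2)(j+k-1)(j+2k-3)}{2^7\,3^3\,5}+O\big((j+k)^2\big).$$
Apart from $O(k)$ Saito--Kurokawa forms when $j=0$, the eigenforms correspond to symplectic cusp forms of level one on $\GL_4$ with positive weights $\frac{j+1}2$ and $\frac{j+2k-3}2$ \cite[Chapter 4]{CR}. Take $j=2z-2$ and $k=r+2$, with $1\le z\le r$. The main term is at least $r^3/C$ and the rest is $O(r^2)$. So for large $r$ there is a symplectic form $\tau_z$ of level one with support $\{z,r+z\}$.

\subsection{The group $G_r$}
Call $r$ \emph{admissible} if $r\equiv0$ or $3\pmod4$. The even positive definite lattices of rank $N=2r+1$ and determinant $2$ then form one genus \cite[Appendix B]{CL}. Let $X_r$ be its set of isometry classes, and let $h_r=|X_r|$. Let $G_r$ be the special orthogonal group of one of these lattices. It is compact over $\R$, split over each $\Q_p$, and reductive over $\Z$. With $K=G_r(\widehat\Z)$ we have $X_r=G_r(\Q)\backslash G_r(\A_f)/K$.

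Let $K(3)$ be the kernel of reduction modulo $3$. The finite group $K/K(3)$ acts on $G_r(\Q)\backslash G_r(\A_f)/K(3)$. Its orbits are the classes $L\in X_r$, and the stabilizers are the groups $\SO(L)$. Burnside's lemma therefore reads
\begin{equation}\label{eq:burnside}
h_r=\sum_{L\in X_r}\ \sum_{g\in\SO(L)}\frac1{|\SO(L)|}.
\end{equation}
The terms with $g=1$ add up to $\mu_r$, by the mass formula \cite{Sie,GHY}. For example, $\mu_3^{-1}=1451520=|\SO(E_7)|$.

We also use Minkowski's bound \cite{Ser}: the exponent of $p$ in the order of a finite group $\Gamma\subset\GL_d(\Q)$ is at most $dp/(p-1)^2$, and is zero for $p>d+1$. Hence
\begin{equation}\label{eq:mink}
|\Gamma|\le(Cd)^d,\quad\text{and}\quad|\Gamma|\le C^d\ \text{ if no prime }p>100\text{ divides }|\Gamma|.
\end{equation}

\subsection{Decomposition of automorphic forms}\label{sec:arthur}

\subsubsection{Dimensions}
Let $A$ be a set of $a$ positive integers, and let $w,w'$ run over the numbers $j-\frac12$, $j\in A$. Put
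\begin{equation}\label{eq:W}
W(A)=2\prod_{k=1}^a\frac{\zeta(2k)}{(2\pi)^{2k}}\ \prod_w2w\prod_{w<w'}(w'^2-w^2).
\end{equation}
Note that $W(\{1,\dots,a\})=\mu_a$.

Suppose that $a$ is admissible. Let $V_A$ be the irreducible representation of $G_a(\R)$ whose infinitesimal character is given by the $w$. Weyl's formula says that $W(A)=\mu_a\dim V_A$. For an open subgroup $K'\subset K$, let $M(A,K')$ be the space of automorphic forms on $G_a$ of level $K'$ with coefficients in $V_A$. Such a form is determined by one vector of $V_A$ for each double coset, so
\begin{equation}\label{eq:dim}
\dim M(A,K')\le[K:K']\,\frac{h_a}{\mu_a}\,W(A),\qquad\dim M(\{1,\dots,a\},K)=h_a.
\end{equation}

\subsubsection{Parameters}
A \emph{parameter} is a formal sum $\psi=\pi_1[d_1]\oplus\dots\oplus\pi_k[d_k]$. Here $\pi_i$ is a self-dual cusp form on $\GL_{m_i}$, symplectic if $d_i$ is odd and orthogonal if $d_i$ is even. The weights of the \emph{factor} $\pi[d]$ are the numbers $w+\frac{d-1}2-s$, where $w$ is a weight of $\pi$ and $0\le s<d$. We write $\pi$ for $\pi[1]$.

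We only consider parameters whose weights are distinct and equal to $\pm(j-\frac12)$, with $j$ in a set $A'$ called the support of $\psi$. Then every $\pi_i$ is regular, the supports of the factors partition $A'$, and $\sum m_id_i=2|A'|$. For $A\subset A'$ with $|A|=a$, number the elements of $A'$ as $1,2,\dots$ in increasing order. Let $\kappa(A,A')$ be the sum of the numbers received by the elements of $A$, that is,
\begin{equation}\label{eq:kappa}
\kappa(A,A')=\frac{a(a+1)}2+\sum_{z\in A'\setminus A}\#\{j\in A:j>z\}.
\end{equation}

Let $|A'|$ be admissible. Arthur's multiplicity formula holds for $G_{|A'|}$ by \cite{Art,AMR,Ta19}, and its signs are made explicit in \cite[Chapter 3]{CR} and \cite[\S8.5]{CL}. It writes the automorphic forms with coefficients in $V_{A'}$ as a direct sum over the parameters $\psi$ of support $A'$, subject to one sign condition for each factor. We use the following parts of it.

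\begin{enumerate}
\item[(M1)] The dimension of $M(A',K)$ is the number of parameters of level one and support $A'$ that satisfy all their sign conditions. We say that these parameters \emph{occur}. The condition of a factor $\pi=\pi[1]$ with support $A$ is
\begin{equation}\label{eq:sign}
(-1)^{\kappa(A,A')}=\prod_{i\,:\,d_i\ \mathrm{even}}\eps(\pi\times\pi_i).
\end{equation}
\item[(M2)] The product of all the conditions always holds. So a parameter with one factor needs no condition, and a parameter with two factors needs only one.
\item[(M3)] Suppose that all $d_i$ equal $1$ and that $\psi$ is unramified outside $p$. Suppose also that its local parameter at $p$ is a sum of unitary characters. The centralizer of this local parameter is a product of general linear and symplectic groups, hence connected. The local packet then consists of the corresponding principal series alone, and the conditions are still (\ref{eq:sign}). When they hold, $\psi$ gives an automorphic representation which is this principal series at $p$ and is unramified at the other primes.
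\end{enumerate}

\section{Symmetry classes of lattices}\label{sec:lattices}

In this section $r$ is admissible and $N=2r+1$. We show that the terms $g\ne1$ of (\ref{eq:burnside}) are negligible. The \emph{mass} of a set $Y$ of isometry classes is $\|Y\|=\sum_{L\in Y}1/|\Or(L)|$.

\subsection{Lattices of given rank and determinant}
Put $v_d=\prod_{j=1}^d\pi^{-j/2}\Gamma(j/2)$. The duplication formula gives $\mu_r=2^{1-r}v_N\prod_{k\le r}\zeta(2k)$, so $v_N\le2^r\mu_r$. For $1\le s\le N/2$ and $y=(N-s)/2$, the log-convexity of $\Gamma$ gives
$$\frac{v_N}{v_sv_{N-s}}=\prod_{j=1}^s\frac{\Gamma(y+j/2)}{\pi^y\,\Gamma(j/2)}\ge\left(\frac{\Gamma(y+1/2)}{\pi^y\,\Gamma(1/2)}\right)^s\ge(N/C)^{ys}.$$
Since $\ell(N-\ell)/2\ge r$ for $1\le\ell\le N-1$, it follows that
\begin{equation}\label{eq:vv}
v_\ell\,v_{N-\ell}\le\mu_r\,(C/N)^{\ell(N-\ell)/2}.
\end{equation}

Let $\mathcal L(d,D)$ be the set of classes of positive definite integral lattices of rank $d$ and determinant $D$. We claim that, if $D$ has at most one odd prime factor,
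\begin{equation}\label{eq:allgenera}
\|\mathcal L(d,D)\|\le C\,v_d\,D^{(d+1)/2}.
\end{equation}
For $d\le2$ there are at most $CD$ reduced forms, which suffices.

Let $d\ge3$. By Siegel's formula \cite{Sie}, the genus of a Gram matrix $S$ has mass $2v_dD^{(d+1)/2}\prod_q\alpha_q^{-1}$. Here, for large $t$, the stabilizer of $S$ modulo $q^t$ in $\GL_d(\Z/q^t)$ has order $2\alpha_q\,q^{td(d-1)/2}$. The orbit of $S$ therefore makes up a fraction $(2\alpha_q)^{-1}\prod_{j\le d}(1-q^{-j})$ of all symmetric matrices modulo $q^t$. Distinct classes over $\Z_q$ have disjoint orbits for large $t$. So the sum of $\alpha_q^{-1}$ over the classes of determinant $D$ is at most $2\prod_{j\ge1}(1-2^{-j})^{-1}<7$. We use this at the one or two primes dividing $2D$. At any other prime there is one class, and $\alpha_q\ge(1-q^{-2})\prod_{j\ge1}(1-q^{-2j})$. The product of these $\alpha_q^{-1}$ is bounded, and (\ref{eq:allgenera}) follows.

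\subsection{Cutting along the fixed space}
Let $Y(p,\ell)$ be the set of $L\in X_r$ having an element $g\in\SO(L)$ of prime order $p$ whose fixed space has codimension $\ell$. As $N$ is odd, $1\le\ell\le N-1$. Moreover $\ell=k(p-1)$ for an integer $k$, so $p\le N$.

Let $L_0$ be the fixed sublattice of $g$, and let $L_1$ be its orthogonal complement in $L$. For $x\in L$, the vector $x'=x+gx+\dots+g^{p-1}x$ lies in $L_0$, and $px-x'$ lies in $L_1$. Thus $L/(L_0\oplus L_1)\cong(\Z/p)^f$ for some $f$. The two orthogonal projections embed this quotient in $p^{-1}L_0/L_0$ and in $(1-g)^{-1}L_1/L_1$. The latter group has order $p^k$. Hence
\begin{equation}\label{eq:glue}
f\le f_0:=\min(k,N-\ell),\qquad\det L_0\cdot\det L_1=2p^{2f}.
\end{equation}

Given $L_0$, $L_1$ and $f$, there are at most $p^{fN}$ such overlattices $L$, one for each subspace of dimension $f$ of $(\Z/p)^N$. The group $\Or(L_0)\times\Or(L_1)$ permutes them, and the stabilizer of $L$ embeds in $\Or(L)$. So their classes have mass at most $p^{fN}/(|\Or(L_0)|\,|\Or(L_1)|)$.

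Now sum over $L_0$ and $L_1$ by (\ref{eq:allgenera}). The determinants contribute at most $(2p^{2f})^{N/2}$, and there are $O(N^2)$ choices of $f$ and $\det L_0$. With (\ref{eq:vv}) we obtain
\begin{equation}\label{eq:Y}
\|Y(p,\ell)\|\le\mu_r\,p^{2f_0N}\,(C/N)^{\ell(N-\ell)/2}.
\end{equation}

\subsection{Symmetries of order $p\le100$}
We have $f_0N\le\min(\ell,N-\ell)\,N\le2\ell(N-\ell)$. The power of $p$ in (\ref{eq:Y}) can thus be absorbed into $C$, and
\begin{equation}\label{eq:smallp}
\|Y(p,\ell)\|\le\mu_r\,(C/N)^r.
\end{equation}

\subsection{Symmetries of order $p>100$}
Here $\ell\ge100$ and $k\le\ell/100$. We distinguish two cases.

\subsubsection{The fixed space is large}
Suppose that $\ell\le N/2$. Then $p^{2f_0N}\le N^{\ell N/50}$ and $\ell(N-\ell)/2\ge\ell N/4$. So (\ref{eq:Y}) gives
\begin{equation}\label{eq:largep1}
\|Y(p,\ell)\|\le\mu_r\,N^{-\ell N/5}\le\mu_r\,N^{-20N}.
\end{equation}

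\subsubsection{The fixed space is small}
Suppose that $\ell>N/2$. We count the lattices $L_1$ directly. Through $g$, each is a module of rank $k$ over $R=\Z[e^{2\pi i/p}]$, and $\det L_1\le2p^{2k}\le2^\ell$.

Choose $x_1,\dots,x_k\in L_1$ in turn, with $x_i$ shortest outside the rational span of $Rx_1+\dots+Rx_{i-1}$. The successive minima of $L_1$ are the lengths $|x_i|$, each repeated $p-1$ times. Minkowski's second theorem gives $\prod|x_i|^{2(p-1)}\le(2\ell)^\ell$, whence $\prod|x_i|^2\le(2N)^k$.

The lattice $L'=\bigoplus Rx_i$, with its action of $g$, is determined by the integers $(x_i,g^sx_j)$, where $1\le i,j\le k$ and $0\le s<p$. There are at most $(2N)^{k^2}$ choices for the norms $|x_i|^2$. There are then at most $\prod_{i,j}(3|x_i||x_j|)^p\le(6N)^{k^2p}$ choices for all these integers.

Next, $L_1/L'$ is a submodule of $L'^*/L'$, where $L'^*$ is the dual lattice. By Hadamard's inequality, $L'^*/L'$ has order at most $(2N)^\ell$. Being a finite quotient of a locally free module of rank $k$, the module $L_1/L'$ is generated by $k$ elements. This leaves at most $(2N)^{\ell k}$ choices. In all, the number of classes $L_1$ is at most $(6N)^{3\ell k}\le(6N)^{3N^2/100}$.

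The lattice $L_0$ has rank $d<N/2$, so $v_d\le N^{N^2/16+N}$. Its determinant $D$ satisfies $D^{(d+1)/2}\le2^NN^{N^2/100}$. By (\ref{eq:mink}) and (\ref{eq:allgenera}), the number of classes $L_0$ is at most $N^{N^2/16+N^2/100+O(N)}$. Lastly, there are at most $p^{kN}\le N^{N^2/100}$ overlattices for each $f$. Since $\frac1{16}+\frac5{100}<\frac18$,
\begin{equation}\label{eq:largep2}
|Y(p,\ell)|\le N^{N^2/8}.
\end{equation}

\subsection{Global result}
By (\ref{eq:burnside}), $h_r-\mu_r$ is nonnegative and is at most the number of $L\in X_r$ with $\SO(L)\ne1$. Consider first those for which no prime $p>100$ divides $|\Or(L)|$. Each lies in some $Y(p,\ell)$ with $p\le100$ and has $|\Or(L)|\le C^N$. By (\ref{eq:smallp}), there are at most $\mu_r(C/r)^r$ of them.

Every other one lies in some $Y(p,\ell)$ with $p>100$ and has $|\Or(L)|\le(CN)^N$. Recall that $\mu_r=N^{N^2/4+o(N^2)}$. By (\ref{eq:largep1}) and (\ref{eq:largep2}), there are at most $\mu_rN^{-18N}$ of these. Therefore
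\begin{equation}\label{eq:class}
\mu_r\le h_r\le\mu_r\big(1+(C/r)^r\big).
\end{equation}

\section{Cusp forms with given weights}\label{sec:forms}

We need two upper bounds. The first is crude and covers all regular forms. The second is precise enough for a factor that fills almost all of a parameter.

\subsection{Arbitrary regular forms}
Fix $m$ weights of absolute value at most $r$. We show that the number of regular forms of level one on $\GL_m$ with these weights is at most
\begin{equation}\label{eq:crude}
(Cr)^{m^2/2}.
\end{equation}
For $m=1$ there is only the trivial character, so let $m\ge2$.

We pass to $F=\Q(\sqrt5)$, over which there is no restriction on the rank of a definite group. The twist of $\pi$ by the quadratic character of $F$ is ramified at $5$, so it is never of level one. By \cite{AC}, the base change $\pi_F$ is therefore cuspidal, and $\pi\mapsto\pi_F$ is injective. The form $\pi_F$ is self-dual, has trivial central character, and is unramified at all finite places. It has the given weights at both real places.

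Define a group $H$ over $F$ as follows.
\begin{itemize}
\item If $\pi$ is symplectic, $H$ is the special orthogonal group of the sum of $m+1$ squares.
\item If $\pi$ is orthogonal and $m$ is even, then $4\mid m$ by \S\ref{sec:regular}, and $H$ is the special orthogonal group of the sum of $m$ squares.
\item If $m$ is odd, $H$ is the unitary group of the standard hermitian form of rank $(m-1)/2$ over the quaternion algebra $(-1,-1)_F$.
\end{itemize}
That algebra splits at every finite place of $F$. So $H$ is split at all finite places and compact at both real places.

Ta\"{\i}bi's theorem \cite{Ta19} applies to $H$. A parameter consisting of one cusp form is subject to no sign condition. Hence distinct $\pi_F$ give linearly independent automorphic forms on $H$, of a fixed level which is hyperspecial at every finite place. Their coefficients are $V\otimes V'$, where $V$ and $V'$ have the given infinitesimal character up to an outer automorphism. There are at most four such pairs, and $\dim V'=\dim V$. If $h$ is the number of double cosets at this level, the number of forms $\pi$ is thus at most $4h(\dim V)^2$.

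Let $e_1,e_2,\dots$ be the degrees of the Weyl group of $H$; they are all even. The mass formula \cite{GHY} gives the mass of the double cosets as $\tau\prod_i\frac14|\zeta_F(1-e_i)|$, where the Tamagawa number $\tau$ is at most $2$. By the functional equation, $|\zeta_F(1-e)|\le(e-1)!^2$. The stabilizers are finite subgroups of $\GL_{4m}(\Q)$. So (\ref{eq:mink}) gives
$$h\le2\,(Cm)^{4m}\prod_i(e_i-1)!^2.$$
In Weyl's formula for $\dim V$, the denominator is $\prod_i(e_i-1)!$. The numerator has at most $m^2/4$ factors, each at most $2r$. Thus $4h(\dim V)^2\le8(Cm)^{4m}(2r)^{m^2/2}$, which proves (\ref{eq:crude}).

\subsection{Large symplectic factors}
From now on $4\mid r$. Let $A\subset\{1,\dots,r\}$ have $a$ elements, with $2r/5\le a<r$, and put $b=r-a$. Assume that $A$ is the support of a factor $\pi_0=\pi_0[1]$ in some parameter $\psi_0$ of support $\{1,\dots,r\}$ that occurs. Set
$$t=0\ \text{ if }a\equiv0,3,\qquad t=1\ \text{ if }a\equiv2,\qquad t=2\ \text{ if }a\equiv1\pmod4.$$
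Then $a+t$ is admissible. Because $4\mid r$, we also have $t<b$.

We shall find a set $A'$, with $A\subset A'\subset\{1,\dots,2r\}$ and $|A'|=a+t$, such that
\begin{equation}\label{eq:embed}
\nu(A)\le C^r\,W(A').
\end{equation}
The method is to complete every form $\pi$ counted by $\nu(A)$ with one and the same auxiliary factor, so that the sum appears on $G_{a+t}$. Distinct $\pi$ then give independent automorphic forms, and (\ref{eq:embed}) follows from (\ref{eq:dim}) and (\ref{eq:class}).

A \emph{gap} is an element $z$ of $\{1,\dots,r\}\setminus A$. It is \emph{odd} if the number of $j\in A$ with $j>z$ is odd. Note that $a(a+1)/2$ is odd when $a\equiv1,2\pmod4$.

\subsubsection{The rank $a$ is admissible}
Take $A'=A$ and no auxiliary factor. By (M2), every $\pi$ occurs.

\subsubsection{$a\equiv1\pmod4$ and there is an odd gap $z$}
Take $\pi\oplus\tau_z$, with $\tau_z$ as in \S\ref{sec:gl4}, so that $A'=A\cup\{z,r+z\}$. By (\ref{eq:kappa}), $\kappa(A,A')$ is even. The right side of (\ref{eq:sign}) is an empty product. So the parameter occurs, by (M2).

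\subsubsection{$a\equiv2\pmod4$ and there is an odd gap $z$}
Take $\pi\oplus\sigma_z$, with $\sigma_z$ as in \S\ref{sec:gl2}, so that $A'=A\cup\{z\}$. Again $\kappa(A,A')$ is even. By (M2) and (M3), we obtain an automorphic representation of $G_{a+1}$ unramified outside $13$. At $13$ it is induced from $\xi\otimes\rho$ on the stabilizer of an isotropic line, where $\rho$ is an unramified principal series of $\SO_{2a+1}(\Q_{13})$.

Let $K_0\subset G_{a+1}(\Z_{13})$ be the stabilizer of that line modulo $13$. Since $\xi$ is tame, the action on the line modulo $13$ makes $\xi$ a character of $K_0$. Consider the function on $G_{a+1}(\Z_{13})$ which is this character times the spherical vector of $\rho$ on $K_0$, and is zero elsewhere. It is a nonzero vector of the induced representation. It is fixed by the stabilizer of a generator of the line modulo $13$, a subgroup of index at most $13^{2a+3}\le C^r$. We apply (\ref{eq:dim}) to this subgroup.

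\subsubsection{$a\equiv1,2\pmod4$ and there is no odd gap}
This is the only case that uses $\psi_0$. By (\ref{eq:kappa}), the number $\kappa(A,\{1,\dots,r\})=\sum_{j\in A}j$ is odd. By (\ref{eq:sign}), $\psi_0$ has a factor $\pi'[d]$, with $d$ even, such that $\eps(\pi_0\times\pi')=-1$.

If $u$ is a positive weight of $\pi'$, then $u-\frac12$ is a weight of $\pi'[d]$, so $u$ is a gap. As this gap is not odd, $\#\{j\in A:j\le u\}\equiv a\pmod2$. If $\pi'$ had even dimension, it would have an even number of positive weights, and (\ref{eq:eps}) would give $\eps(\pi_0\times\pi')=1$. So $\pi'$ has odd dimension and has the weight $0$. Then $\frac12$ is a weight of $\pi'[d]$, and $1$ is a gap. That gap is not odd either, so $a$ is even. Hence $a\equiv2\pmod4$ and $1\notin A$.

Take $\pi\oplus\mathbf 1[2]$, where $\mathbf 1$ is the trivial character, so that $A'=A\cup\{1\}$. Now $\kappa(A,A')=a(a+1)/2+a$ is odd. By (\ref{eq:eps}), $\eps(\pi)=(-1)^{\sum_{j\in A}j}=-1$. So (\ref{eq:sign}) holds and the parameter occurs.

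\subsubsection{Global result}
These four cases establish (\ref{eq:embed}). It remains to compare $W(A')$ with $\mu_r$. Adding one element to a set of size $s$ multiplies (\ref{eq:W}) by
$$\frac{\zeta(2s+2)}{(2\pi)^{2s+2}}\ 2w\prod_{w'}|w-w'|\,(w+w'),$$
where $w$ is the new weight and $w'$ runs over the $s$ old ones. If $s<r$ and all the weights are at most $2r$, this factor is at most $(2r)^{2r}$. Hence $W(A')\le(2r)^{2rt}\,W(A)$.

In the other direction, the $w+w'$ are distinct positive integers, so their product is at least $s!$. The $w-w'$ are distinct nonzero integers, so $\prod|w-w'|\ge\lfloor s/2\rfloor!\,\lceil s/2\rceil!\ge s!/2^s$. For $s\ge2r/5$, the factor is therefore at least $(r/C)^{2s}$. Filling the $b$ gaps one at a time gives $\mu_r\ge(r/C)^{b(2r-b-1)}\,W(A)$. We conclude that
\begin{equation}\label{eq:sharp}
\nu(A)\le\mu_r\,C^{rb}\,r^{\,2rt-b(2r-b-1)}.
\end{equation}

\section{Composite classes of parameters}\label{sec:param}

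Let $4\mid r$, and consider the parameters of level one and support $\{1,\dots,r\}$ that occur. By (\ref{eq:dim}) and (M1), there are $h_r$ of them. By (M2), they include all the $c_{2r}$ cusp forms of this support. Call the others \emph{composite}, and let $E_r$ be their number. Thus
\begin{equation}\label{eq:subtract}
c_{2r}=h_r-E_r.
\end{equation}

The \emph{shape} of a sum of factors consists of the partition of its support and of the integer $d_i$ attached to each part. It determines the weights of every $\pi_i$. A given support of size $b\le r$ carries at most $b^b(2r)^b\le(2r)^{2b}$ shapes. A factor is \emph{large} if it has $d_i=1$ and its support has at least $2r/5$ elements.

\subsection{Parameters without a large factor}
If $d_i=1$, then $m_i<4r/5$. If $d_i\ge2$, then $m_i\le r$. In both cases $m_i^2\le\frac{4r}5\,m_id_i$, so $\sum m_i^2\le8r^2/5$. By (\ref{eq:crude}) and (\ref{eq:mu}), the number of these parameters is at most
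\begin{equation}\label{eq:nolarge}
(2r)^{2r}(Cr)^{4r^2/5}\le\mu_r\,r^{-r^2/6}.
\end{equation}

\subsection{Parameters with a large factor}
Choose a large factor of a composite parameter. Its support $A$ has $b$ gaps, with $1\le b\le3r/5$. There are at most $r^b$ choices for $A$, and (\ref{eq:sharp}) bounds the number of choices for the factor. The remaining factors have $\sum m_i\le2b$. By (\ref{eq:crude}), there are at most $(2r)^{2b}(Cr)^{2b^2}$ choices for them. For a given $b$, the number of parameters is thus at most
\begin{equation}\label{eq:large}
\mu_r\,C^{rb}\,r^{-2r(b-t)+3b^2+4b}.
\end{equation}

If $b\le100$, then $b-t\ge1$ shows that this is at most $\mu_r(C/r)^{2r}$. If $100<b\le3r/5$, we use $t\le2$. The exponent of $r$ is at most $-rb/5+4r+4b\le-3rb/20$, so (\ref{eq:large}) is at most $\mu_r\,r^{-rb/10}\le\mu_r\,r^{-10r}$.

\subsection{Global result}
Summing over $b$ and adding (\ref{eq:nolarge}), we find
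\begin{equation}\label{eq:E}
E_r\le\mu_r\,(C/r)^{2r}.
\end{equation}

\section{Conclusion}

Substituting (\ref{eq:class}) and (\ref{eq:E}) into (\ref{eq:subtract}) gives, for large $r$ divisible by $4$,
$$1-(C/r)^{2r}\le\frac{c_{2r}}{\mu_r}\le1+(C/r)^r.$$
This proves (\ref{eq:main}). Each of these forms contributes a line to $H^{n^2/4}_{\rm cusp}(\GL_n(\Z),\mathbb C)$, so the statement on cohomology follows from (\ref{eq:mu}).

Table \ref{table} collects the classes that were discarded. It shows that almost every lattice in $X_r$, counted by isometry class, has no isometries other than $\pm1$. It also shows that almost every Hecke eigenform on $X_r$ comes from a cusp form on $\GL_{2r}$.

\begin{table}[ht]
\caption{Upper bounds for the discarded classes, divided by $\mu_r$}\label{table}
\begin{center}
\begin{tabular}{|l|l|}\hline
Class & Bound\\ \hline
Lattices with $\SO(L)\ne1$ and no symmetry of prime order $p>100$ & $(C/r)^r$\\ \hline
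Lattices with a symmetry of prime order $p>100$ & $N^{-18N}$\\ \hline
Composite parameters with a large factor & $(C/r)^{2r}$\\ \hline
Composite parameters without a large factor & $r^{-r^2/6}$\\ \hline
\end{tabular}
\end{center}
\end{table}

The proof does not cover the other residues of $n$ modulo $8$, because it needs both $r$ and $r-1$ to be admissible. We have not computed $C$, so we do not lower the smallest known value $n=79$.

\end{document}
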